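\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Fact}[thm]{Fact}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pinch}{pinch}

\begin{document}
\title{Pinching, signatures, and a Milnor--Wood inequality\\
for negatively curved vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that the total space of an oriented plane bundle over a closed oriented surface $\Sigma$ of genus at least two has a complete metric with sectional curvatures in $[a,b]$, where $b<0$. We prove that its Euler number satisfies $|e|\le C\,(a/b)\,|\chi(\Sigma)|$, with $C$ universal. This has the optimal order in both the genus and the pinching, and for $a=b$ it is the Gromov--Lawson--Thurston conjecture up to the factor $C$. Consequently, Belegradek's finiteness theorem for negatively curved vector bundles holds with no restriction on the dimension of the base. We also show that the pinching which forces the rational Pontrjagin classes of an $n$-manifold with given fundamental group to vanish has order $n^{-1/2}$, and we disprove a conjecture of Kapovich on intersection numbers.
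\end{abstract}

\section{Introduction}

By a theorem of Anderson~\cite{And}, every vector bundle over a closed negatively curved manifold $M$ has a complete metric on its total space with sectional curvatures in some interval $[a,b]$, where $a\le b<0$. Restrictions on the bundle appear once the \emph{pinching} $a/b$ is fixed. Belegradek~\cite[Theorem 1.4]{Bel} proved that only finitely many bundles of each rank then remain, provided $\dim M\ge3$. His compactness argument gives no estimate. It also needs $\pi_1(M)$ not to split over a virtually nilpotent subgroup, and so it does not apply to surfaces.

For surfaces the question is older. Gromov, Lawson and Thurston~\cite{GLT} found complete hyperbolic metrics on nontrivial plane bundles over closed surfaces $\Sigma$. They conjectured that the Euler number of such a bundle obeys the Milnor--Wood inequality $|e|\le|\chi(\Sigma)|$. There are examples with $|e/\chi|=3/5$~\cite{AC}, and Kuiper observed that the inequality holds if the zero section is an embedded minimal surface (see~\cite[\S1.4]{Kap}). The best general bound we know of is that of Kapovich~\cite{Kap}. It is proved in constant curvature, and is recorded in~\cite{AC} as $|e|\le\exp\exp(10^8|\chi(\Sigma)|)$.

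Our main result is a linear bound, valid in variable curvature.

\begin{thm}\label{main}
There is a universal constant $C$ with the following property. Let $N$ be a complete oriented Riemannian $4$-manifold with sectional curvatures in $[a,b]$, where $b<0$. Let $\Sigma\subset N$ be a smoothly embedded, $\pi_1$-injective, closed oriented surface of genus at least two. Then
\[
|\Sigma\cdot\Sigma|\le C\,\frac ab\,|\chi(\Sigma)|.
\]
\end{thm}

Nothing is assumed about the injectivity radius or the ends of $N$. We do not compute $C$, and the conjectured value $C=1$ for $a=b$ is not proved here. Apart from the constant, the estimate cannot be improved. Following~\cite{Bel}, write $\pinch(N)$ for the infimum of $a/b$ over all complete metrics on $N$ with curvatures in an interval $[a,b]$, $b<0$. The next theorem determines this invariant for plane bundles up to a universal factor.

\begin{thm}\label{pinch}
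Let $E$ be the total space of the oriented plane bundle with Euler number $e$ over a closed oriented surface $\Sigma$ of genus at least two. Then
\[
\max\Big\{1,\ \frac1C\Big|\frac e{\chi(\Sigma)}\Big|\Big\}
\ \le\ \pinch(E)\ \le\ 4+8\Big|\frac e{\chi(\Sigma)}\Big|.
\]
\end{thm}

In particular, the hypothesis on the dimension can be removed from Belegradek's theorem.

\begin{cor}\label{finite}
For every closed negatively curved manifold $M$, every $k$, and all $a\le b<0$, only finitely many isomorphism classes of rank $k$ vector bundles over $M$ have a complete metric with curvatures in $[a,b]$ on the total space.
\end{cor}

The proof of Theorem~\ref{main} works with homology mod $2$. After passing to a finite cover, we represent the class of $\Sigma$ by a surface $F$, possibly nonorientable, which lies in a hypersurface and whose first Betti number is bounded linearly by the area of a straight cycle. We then compare the signatures of the double covers branched along $\Sigma$ and along $F$. Such comparisons go back to Massey~\cite{Mas}, Rokhlin~\cite{Rok}, and Gordon and Litherland~\cite{GL}. Signature defects were bounded linearly by the size of a triangulation in work of Cha~\cite{Cha} and, for knots, of Davies, Juh\'asz, Lackenby and Toma\v sev~\cite{DJLT}. Kapovich~\cite[\S1.6]{Kap} had suggested approaching the problem through $\eta$-invariants.

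We next turn to Pontrjagin classes. Let $\mathcal M_{a,b,\pi,n}$ be the class of $n$-manifolds with fundamental group $\pi$ that admit a complete metric with curvatures in $[a,b]$. Suppose that the Betti numbers of $\pi$ in degrees divisible by four are finite. By~\cite[Theorem 1.2]{Bel}, the manifolds in $\mathcal M_{-1-\epsilon,-1,\pi,n}$ have zero rational Pontrjagin classes for some unspecified $\epsilon(n,\pi)>0$, provided $\pi$ is finitely presented and its nilpotent subgroups have cohomological dimension at most two. Ontaneda's examples~\cite{Ont} show that $\epsilon$ must depend on $\pi$. We drop both provisos and find the optimal dependence on $n$.

\begin{thm}\label{pont}
\textup{(1)} Let $\pi$ be a group with $\dim H_{4i}(\pi;\Q)<\infty$ for all $i>0$. There is $c=c(\pi)>0$ such that, for every $n$, all manifolds in $\mathcal M_{-1-c/\sqrt n,\,-1,\pi,n}$ have zero rational Pontrjagin classes.

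\textup{(2)} There are a closed hyperbolic $4$-manifold $B$ and a constant $c'$ such that, for all large $n$, some manifold in $\mathcal M_{-1-c'/\sqrt n,\,-1,\pi_1(B),n}$ has nonzero rational first Pontrjagin class.
\end{thm}

Part (1) combines Chern--Weil theory with the straightening argument of Gromov and Thurston~\cite{Gro}, and its qualitative form may be known to experts.

Finally, Kapovich~\cite[Theorem 1.2]{Kap} bounded the intersection number of \emph{two} $\pi_1$-injective surfaces in a hyperbolic $4$-manifold in terms of their genera. He conjectured that, under pinched negative curvature, the intersection number of any two surfaces is bounded in terms of their Euler characteristics and the pinching~\cite[Conjecture 1.11]{Kap}. In contrast with Theorem~\ref{main}, this is false.

\begin{thm}\label{counter}
For every $\epsilon>0$ and every integer $m>0$, there is a complete oriented $4$-manifold with curvatures in $[-1-\epsilon,-1]$ that contains two embedded $\pi_1$-injective closed oriented surfaces of genus two with intersection number $m$.
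\end{thm}

\paragraph{Synopsis of the paper.}
Section~\ref{s:tri} converts area bounds into combinatorial ones. Section~\ref{s:surf} contains two topological propositions and the proof of Theorem~\ref{main}. Theorem~\ref{pinch}, Corollary~\ref{finite} and Theorem~\ref{pont} are proved in Section~\ref{s:app}, and Theorem~\ref{counter} in Section~\ref{s:dig}. The metrics that show the estimates to be sharp are constructed in the appendix.

\section{Straight cycles and triangulations}\label{s:tri}

Manifolds and embeddings are smooth. The symbols $C_1,C_2,\dots$ denote positive universal constants. The \emph{standard metric} on a simplicial complex is the path metric in which all simplices are regular Euclidean simplices with unit edges. We use three known results.

\begin{Fact}[\cite{Gro,IY}]\label{straight}
In a complete manifold with curvatures at most $b<0$, every singular cycle is homologous to the cycle obtained by straightening its simplices, that is, by iterated geodesic coning in the universal cover. A straight simplex of dimension $d\ge2$ has volume at most $4|b|^{-d/2}$, whatever the ambient dimension.
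\end{Fact}

\begin{Fact}[\cite{Bow}; see \cite{BDG} for compact manifolds]\label{bowditch}
A complete Riemannian manifold with bounded sectional curvatures and injectivity radius bounded away from zero has a smooth triangulation that is bilipschitz for the standard metric. The bilipschitz constant depends only on the dimension and on these bounds.
\end{Fact}

\begin{Fact}[\cite{FF}, {\cite[\S10.3]{Eps}}]\label{deform}
In a $4$-dimensional simplicial complex with the standard metric, an integral Lipschitz $2$-cycle of area $A$ is homologous to a simplicial cycle in which at most $C_1A$ triangles have nonzero coefficient.
\end{Fact}

Our manifolds may have cusps, so we need the following version of the last two facts.

\begin{prop}\label{triangulate}
Let $(N,g)$ be a complete $4$-manifold with curvatures in $[-1,0]$. Then $N$ has a smooth triangulation with these properties.
\begin{enumerate}
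\item Each vertex lies in at most $C_2$ simplices.
\item Every integral Lipschitz $2$-cycle of area $A$ that is supported in $\{\inj\ge1\}$ is homologous to a simplicial cycle with at most $C_3A$ triangles.
\end{enumerate}
\end{prop}

\begin{proof}
Since the curvature is nonpositive, $\inj(x)$ is half the least displacement of a lift of $x$ by a nontrivial deck transformation. Hence $r=\min\{1,\inj\}$ is $1$-Lipschitz. Choose a maximal family of points $x_j$ for which the balls $B(x_j,r_j/100)$ are disjoint, where $r_j=r(x_j)$. The balls $B(x_j,r_j/20)$ cover $N$. The balls $B(x_j,r_j/10)$ have universally bounded overlap, by volume comparison.

Fix a smooth function $\psi\colon[0,\infty)\to[0,1]$ that equals $1$ on $[0,1/20]$ and $0$ on $[1/10,\infty)$, and put
\[
\rho(x)=\sum_j r_j\,\psi\big(d(x,x_j)/r_j\big).
\]
This function is smooth, and Hessian comparison gives
\[
r/C_4\le\rho\le C_4r,\qquad |\nabla\rho|\le C_4,\qquad |\nabla^2\rho|\le C_4/r.
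\]
The metric $g'=\rho^{-2}g$ is complete. Its curvature on the plane spanned by $g$-orthonormal vectors $X,Y$ is
\[
\rho^2K_g(X,Y)+\rho\big(\nabla^2\rho(X,X)+\nabla^2\rho(Y,Y)\big)-|\nabla\rho|^2,
\]
which is universally bounded. Each $g$-ball $B(x,r(x)/2)$, with the metric $g'$, is uniformly bilipschitz to a Euclidean ball of radius $1/2$. So the unit balls of $g'$ have volume bounded below, and by~\cite[\S4]{CGT} the injectivity radius of $g'$ has a universal positive lower bound.

Apply Fact~\ref{bowditch} to $g'$. The $4$-simplices at a vertex have volumes bounded below and lie in a ball of bounded radius, which proves (1). On $\{\inj\ge1\}$ we have $g'\le C_4^2g$, so (2) follows from Fact~\ref{deform}.
\end{proof}

\section{Surfaces in four-manifolds}\label{s:surf}

In this section homology and cohomology have coefficients in $\Z_2$ unless others are shown, and $b_j=\dim H_j(\,\cdot\,;\Z_2)$. Let $N$ be an oriented $4$-manifold without boundary. A closed embedded surface $S\subset N$, which need not be connected or orientable, has an integer normal Euler number $e(S)$. If $S$ is oriented, then $e(S)=S\cdot S$. Call a class in $H_2(N)$ \emph{even} if its Poincar\'e dual in $H^2_c(N)$ maps to zero in $H^2(N)$.

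\subsection{Branched double covers}

We use the following case of the $G$-signature theorem~\cite[\S6]{AS}; see also~\cite{Mas,GL}. If $Z\to Z'$ is a double cover of closed oriented $4$-manifolds, branched along a closed surface $S\subset Z'$, orientable or not, then
\begin{equation}\label{gsign}
\sign Z=2\sign Z'-\tfrac12e(S).
\end{equation}

\begin{prop}\label{compare}
Suppose that $b_2(N)<\infty$ and that the closed embedded surfaces $S_0,S_1\subset N$ represent the same even class. Then
\[
|e(S_0)-e(S_1)|\le 8b_2(N)+2b_1(S_0)+2b_1(S_1).
\]
\end{prop}

\begin{proof}
Choose a compact codimension zero submanifold $W$ whose interior contains $S_0$ and $S_1$, and in which they are homologous. Put $V=N\setminus\operatorname{int}W$. The Thom classes $u_i\in H^2(N,N\setminus S_i)$ have the same image in $H^2(N,V)\cong H_2(W)$, and they vanish in $H^2(N)$. Thus $u_i=\delta w_i$ with $w_i\in H^1(N\setminus S_i)$. The class $w_0|_V-w_1|_V$ has zero coboundary in $H^2(N,V)$, so it extends to $N$. After adding this extension to $w_1$, we may assume that $w_0|_V=w_1|_V$.

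The equation $\delta w_i=u_i$ says that $w_i$ is nonzero on every meridian of $S_i$. Hence $w_i$ defines a double cover $N_i\to N$ branched along $S_i$. Let $W_i\subset N_i$ be the preimage of $W$. The two covers agree over $\partial W$. Therefore $W_0\cup(-W_1)$ is a double cover of $W\cup(-W)$, branched along $S_0$ in the first half and $S_1$ in the second. As $W\cup(-W)$ has signature zero, \eqref{gsign} and Novikov additivity give
\begin{equation}\label{difference}
|e(S_0)-e(S_1)|=2\,|\sign W_0-\sign W_1|.
\end{equation}

We claim that $|\sign W_i|\le b_2(N_i)$. Choose $x_1,\dots,x_r\in H_2(W_i;\Z)$ with nonsingular intersection matrix, where $r\ge|\sign W_i|$. The homomorphism
\[
H_2(N_i;\Z)\to\Z^r,\qquad y\mapsto(y\cdot x_1,\dots,y\cdot x_r),
\]
has image isomorphic to $\Z^r$. So $H_2(N_i;\Z)\otimes\Z_2$ has dimension at least $r$. This group embeds in $H_2(N_i)$, and the claim follows. Note that $H_2(N_i;\Z)$ need not be finitely generated for this argument.

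Now triangulate the pair $(N,S_i)$. Sending each simplex outside $S_i$ to the sum of its two lifts gives an exact sequence of mod $2$ chain complexes
\[
0\to C_*(N,S_i)\to C_*(N_i)\to C_*(N)\to0.
\]
Hence $b_2(N_i)\le b_2(N,S_i)+b_2(N)\le2b_2(N)+b_1(S_i)$. Substitution in~\eqref{difference} completes the proof.
\end{proof}

\subsection{Representatives with zero normal Euler number}

\begin{prop}\label{represent}
Suppose that $N$ has a smooth triangulation in which each vertex lies in at most $C_2$ simplices. Let $z$ be a simplicial mod $2$ cycle with $t$ triangles whose class is even. Then $[z]$ is represented by a closed embedded surface $F$ with $e(F)=0$ and $b_1(F)\le C_5t$.
\end{prop}

\begin{proof}
Let $U$ be the regular neighborhood of the support of $z$ in the second barycentric subdivision. At most $3C_2t$ simplices of $N$ meet this support, and their union contains $U$. So the closed $3$-manifold $\partial U$ has a triangulation with at most $C_5t$ triangles. By Hirsch's theorem on smooth regular neighborhoods~\cite{Hir}, we may take $U$ to be a smooth submanifold without changing the PL type of $\partial U$.

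Put $V=N\setminus\operatorname{int}U$. The class $[z]\in H_2(U)$ is dual to an element of $H^2(U,\partial U)\cong H^2(N,V)$. Since $[z]$ is even, this element is $\delta w$ for some $w\in H^1(V)$. Under duality, the coboundary $H^1(\partial U)\to H^2(U,\partial U)$ becomes the map $H_2(\partial U)\to H_2(U)$ induced by inclusion. Thus $[z]$ is represented by any surface in $\partial U$ that is dual to $w|_{\partial U}$.

Represent $w|_{\partial U}$ by a simplicial cocycle. On each tetrahedron where this cocycle is nonzero, it takes the value $1$ precisely on the edges that join the two parts of some partition of the vertices. The midpoints of those edges span a triangle or a quadrilateral. These pieces fit together into a closed surface $F\subset\partial U$ dual to $w|_{\partial U}$. Each triangle of $\partial U$ contains at most one edge of $F$, so $b_1(F)\le C_5t$.

Finally, smooth $F$ inside $\partial U$. The outward normal of $U$ is a nowhere zero section of the normal bundle of $F$ in $N$, so $e(F)=0$.
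\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $\kappa=a/b\ge1$, $\chi=\chi(\Sigma)$ and $e=\Sigma\cdot\Sigma$. Rescale the metric so that its curvatures lie in $[-1,-1/\kappa]$. Replace $N$ by the cover corresponding to $\Gamma=\pi_1(\Sigma)$. The surface lifts to an embedded surface with the same normal bundle. Since $N$ and $\Sigma$ are aspherical, the inclusion $\Sigma\subset N$ is now a homotopy equivalence.

The integral fundamental class of $\Sigma$ is represented by $2|\chi|+2\le3|\chi|$ singular triangles. By Fact~\ref{straight}, it is represented in $N$ by a straight cycle $c$ of area at most $12\kappa|\chi|$.

Let $K$ be a compact subset of the universal cover that projects onto the support of $c$. Only finitely many nontrivial elements of $\Gamma$ move a point of $K$ by a distance at most $2$. Surface groups are residually finite, so $\Gamma$ has a normal subgroup $\Gamma'$ of finite index $d$ that contains none of these elements. Intersecting it with a subgroup of index two, we arrange that $d$ is even. Let $N'\to N$ be the corresponding cover, and let $\Sigma'$ and $c'$ be the full preimages of $\Sigma$ and $c$. Then $\Sigma'\subset N'$ is a homotopy equivalence, and
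\[
b_2(N')=1,\qquad b_1(\Sigma')=d|\chi|+2,\qquad e(\Sigma')=de.
\]
The dual of $[\Sigma']$ restricts to $de\bmod2=0$ in $H^2(\Sigma')\cong H^2(N')$. So the class $[\Sigma']$ is even.

The cycle $c'$ represents $[\Sigma']$ and has area at most $12\kappa d|\chi|$. Because $\Gamma'$ is normal, the injectivity radius of $N'$ is at least $1$ on the whole support of $c'$. Apply Proposition~\ref{triangulate} to $N'$ and reduce mod $2$. This represents $[\Sigma']$ by a simplicial cycle with at most $12C_3\kappa d|\chi|$ triangles. Proposition~\ref{represent} then gives a surface $F$ in the same mod $2$ class with
\[
e(F)=0,\qquad b_1(F)\le12C_3C_5\,\kappa d|\chi|.
\]
By Proposition~\ref{compare} applied to $\Sigma'$ and $F$,
\[
d|e|\le8+2(d|\chi|+2)+24C_3C_5\,\kappa d|\chi|.
\]
Divide by $d$. Since $d|\chi|\ge4$ and $\kappa\ge1$, the theorem holds with $C=5+24C_3C_5$.
\end{proof}

\section{Vector bundles and Pontrjagin classes}\label{s:app}

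\subsection{Finiteness of vector bundles}

\begin{proof}[Proof of Theorem~\ref{pinch}]
For the lower bound, apply Theorem~\ref{main} to the zero section. The upper bound is Proposition~\ref{plane}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{finite}]
The case $\dim M\ge3$ is~\cite[Theorem 1.4]{Bel}, so let $M$ be a surface. A bundle of rank $k\ne2$ over $M$ is determined by its first two Stiefel--Whitney classes, so there are only finitely many of these.

Let $k=2$, and fix one of the finitely many possible first Stiefel--Whitney classes $w$. The bundle is then determined by its Euler class in $H^2(M;\Z^w)$, where $\Z^w$ denotes twisted coefficients. This group is $\Z_2$ unless $w=w_1(M)$, in which case it is $\Z$. In the latter case the total space is orientable. If $M$ is orientable, Theorem~\ref{main} bounds the Euler number. Otherwise apply that theorem over the orientation cover of $M$, where the Euler number is doubled.
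\end{proof}

\subsection{The pinching that kills Pontrjagin classes}

\begin{proof}[Proof of Theorem~\ref{pont}\,(1)]
Let $N$ be a complete $n$-manifold with curvatures in $[-1-\epsilon,-1]$. Let $s_i\in H^{4i}(N;\Z)$ be the $i$th Newton polynomial in the Pontrjagin classes of $TN$. Its real image is represented by a multiple of $\tr\Omega^{2i}$, where $\Omega$ is the curvature matrix and the factor depends only on $i$.

Let $\theta$ be a local orthonormal coframe, written as a column, and write $\Omega=-\theta\wedge\theta^T+P$. The first term is the curvature matrix of constant curvature $-1$. We have $\theta^T\wedge\theta=0$. The first Bianchi identity and skew-symmetry then give $P\wedge\theta=0$ and $\theta^T\wedge P=0$. Expanding the power, we obtain
\[
\tr\Omega^{2i}=\tr P^{2i}.
\]

The tensor $P$ is an algebraic curvature tensor with sectional curvatures in $[-\epsilon,0]$. By polarization, the endomorphism $P(X,Y)$ has operator norm at most $C_6\epsilon$ for unit vectors $X,Y$. Hence $\tr P^{2i}$ has comass at most $n\epsilon^{2i}$ times a constant depending only on $i$. If $\beta\in H_{4i}(N;\Z)$ is represented by $t$ singular simplices, Fact~\ref{straight} gives
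\begin{equation}\label{chernweil}
|\langle s_i,\beta\rangle|\le A_i\,t\,n\,\epsilon^{2i},
\end{equation}
where $A_i$ depends only on $i$.

We may assume that $\pi$ has finite cohomological dimension, since otherwise all the classes $\mathcal M_{a,b,\pi,n}$ are empty. Then finitely many homogeneous integral classes span $\bigoplus_{i>0}H_{4i}(\pi;\Q)$. Fix singular cycles representing them in a $K(\pi,1)$, and map them to $N$ by a homotopy equivalence. If $\epsilon=c/\sqrt n$ with $c\le1$, then $n\epsilon^{2i}\le c^2$. So, for $c$ small in terms of $\pi$ alone, the right side of~\eqref{chernweil} is less than $1$ on all these cycles. The left side is an integer and therefore vanishes. Thus every $s_i$ is rationally zero. By Newton's identities, so is every Pontrjagin class.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pont}\,(2)]
Charney and Davis~\cite[\S6]{CD} constructed a closed orientable hyperbolic $4$-manifold $B$ with four closed orientable hypersurfaces whose common intersection is transverse and consists of one point. The Pontrjagin--Thom maps of these hypersurfaces combine to a smooth map $f\colon B\to T^4$ of degree $\pm1$.

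We use the standard almost flat bundles on tori. Give $T^2$ unit area. On a $q$-fold cover of $T^2$, take a line bundle of degree one with constant curvature. Its direct image $L_q$ on $T^2$ is a Hermitian bundle of rank $q$ with curvature $-(2\pi\sqrt{-1}/q)\,dx_1\wedge dx_2\cdot\mathrm{Id}$. The bundle $W=f^*(L_q\boxtimes L_q)$ has complex rank $q^2$ and curvature
\[
-\frac{2\pi\sqrt{-1}}q\,f^*\omega\cdot\mathrm{Id},\qquad
\omega=dx_1\wedge dx_2+dx_3\wedge dx_4.
\]
Hence $p_1(W_\R)=2\,\mathrm{ch}_2(W)=f^*[\omega^2]\ne0$.

Given $n$, take the largest $q$ with $4+2q^2\le n$, and let $N$ be the total space of $W\oplus\R^{\,n-4-2q^2}$. The hyperbolic manifold $B$ has $p_1=0$ rationally, by~\eqref{chernweil} with $\epsilon=0$. So $p_1(TN)$ is rationally nonzero. By Proposition~\ref{almostflat}, $N$ has a complete metric whose curvatures differ from $-1$ by $O(1/q)=O(n^{-1/2})$. Rescaling finishes the proof.
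\end{proof}

\section{Digression: intersections of two surfaces}\label{s:dig}

In variable curvature, the shape of a cusp torus can drift arbitrarily far along a horosphere. This is the source of the examples in Theorem~\ref{counter}.

\begin{proof}[Proof of Theorem~\ref{counter}]
\emph{The cusp.} On $T=\R^2/\Z^2$, take straight circles $\gamma_0,\gamma_1$ in the primitive classes $(1,0)$ and $(1,m)$. For $j=0,1$, choose a flat metric $q_j$ on $T$ and an isometry of $(T,q_j)$ with $\{(s,t)\in\R/6\Z\times\R/10\Z\}$ that takes $\gamma_j$ to $\{t=0\}$. Put $q_\lambda=(1-\lambda)q_0+\lambda q_1$.

Let $R$ be large, and put $u_i=iR$ for $i=1,\dots,4$. Fix a smooth function $\psi\colon\R\to[0,1]$ that equals $1$ on $(-\infty,1/2]$ and $0$ on $[1,\infty)$. On $E=T\times\{(u,y):y>0\}$, consider the metric
\[
\frac{du^2+dy^2+q_{\lambda(u,y)}}{y^2},\qquad
\lambda(u,y)=\sum_{i=2,4}\psi\Big(\frac{\log((u-u_i)^2+y^2)}{\log R}\Big).
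\]
The two summands have disjoint supports, so $0\le\lambda\le1$. The metric is bilipschitz to the one with $\lambda=0$, and hence is complete.

When $\lambda$ is constant, the metric is hyperbolic. In our case $y|\partial\lambda|$ and $y^2|\partial^2\lambda|$ are uniformly $O(1/\log R)$. Use a dilation of the universal cover to move a given point to height $y=1$. The $2$-jet of the metric there is within $O(1/\log R)$ of the $2$-jet of the hyperbolic metric obtained by freezing $\lambda$. So the curvatures tend uniformly to $-1$ as $R\to\infty$.

On $\{|u-u_i|\le3,\ y\le3\}$ we have $\lambda=0$ for odd $i$ and $\lambda=1$ for even $i$. On this region we use the coordinates $(s,t)$ of the corresponding flat metric.

\emph{Attaching punctured tori.} Let $G$ be the commutator subgroup of $\mathrm{PSL}(2,\Z)$. The quotient $\mathbf H^2/G$ is a once-punctured torus, and the stabilizer of $\infty$ is generated by $s\mapsto s+6$. Extend the action to $\mathbf H^4=\{(u,s,t,y):y>0\}$, with $\mathbf H^2=\{u=t=0\}$. Every element of $G$ that does not fix $\infty$ moves the region $\{u^2+t^2+y^2>1\}$ off itself. So the quotient of this region by $s\mapsto s+6$ embeds in $Q=\mathbf H^4/G$. Let $Q_0$ be the complement in $Q$ of the image of $\{\max(|u|,|t|,y)>2\}$.

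For each $i$, remove the box $\{\max(|u-u_i|,|t|,y)<2\}$ from $E$ and glue in a copy of $Q_0$. The two metrics agree on the collar where this maximum lies between $2$ and $3$, and the collar has width bounded below. We obtain a complete orientable manifold $N$. For large $R$, after rescaling, its curvatures lie in $[-1-\epsilon,-1]$.

\emph{The surfaces.} The $i$th copy of $\mathbf H^2/G$ leaves $Q_0$ along the vertical annulus $\gamma_j\times\{u_i\}\times[2,\infty)$, where $j=0$ for odd $i$ and $j=1$ for even $i$. Cut the first and third copies off at $y=3$, and join them by $\gamma_0\times[u_1,u_3]\times\{3\}$. Cut the second and fourth off at $y=4$, and join them by $\gamma_1\times[u_2,u_4]\times\{4\}$. Rounding corners gives two embedded orientable surfaces of genus two. They meet only in $T\times\{(u_2,3)\}$, so their intersection number is $\pm\gamma_0\cdot\gamma_1=\pm m$. The sign is fixed by the choice of orientations.

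By van Kampen's theorem, $\pi_1(N)$ is obtained from $\pi_1(T)$ by amalgamating four copies of $G$ along their cusp subgroups. Each surface group is the amalgam of two of these copies along their common cusp subgroup. It injects by the normal form theorem for amalgamated products.
\end{proof}

\appendix
\section{Metrics on vector bundles}

The metrics below are warped connection metrics of the kind used by Anderson~\cite{And}. We keep track of their pinching.

\begin{prop}\label{plane}
Let $E$, $e$ and $\Sigma$ be as in Theorem~\ref{pinch}, and put $s=(2+4|e/\chi(\Sigma)|)^{-1}$. Then $E$ has a complete metric with curvatures in $[-2,-s]$.
\end{prop}

\begin{proof}
Let $g_\Sigma$ have constant curvature $-s$. On the unit circle bundle, choose a connection form $\vartheta$ for which $d\vartheta$ is a constant multiple $\delta$ of the area form. By Gauss--Bonnet, $|\delta|=s|e/\chi(\Sigma)|\le1/4$. With $h=\cosh r$ and $v=\sinh r$, the formula
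\[
g=dr^2+h^2g_\Sigma+v^2\vartheta^2
\]
defines a smooth complete metric on $E$.

For $r>0$, take an orthonormal frame with $e_1,e_2$ horizontal, $e_3$ tangent to the circle, and $e_4=\partial_r$. Put $f=\delta v/h^2$, so that $f^2\le1/64$. O'Neill's formulas for the level sets of $r$, together with the Gauss and Codazzi equations, give
\[
K_{12}=-\frac{s+v^2}{h^2}-\frac{3f^2}4,\qquad
K_{13}=K_{23}=-1+\frac{f^2}4,\qquad
K_{14}=K_{24}=K_{34}=-1,
\]
\[
R_{1342}=R_{1423}=-\tfrac12R_{1234},\qquad
|R_{1234}|=|f|\Big(\frac{v'}v-\frac{h'}h\Big)=\frac{|\delta|}{h^3}.
\]
All components not determined by these vanish.

Let $\sigma_{ij}$ be the coordinates of a unit decomposable bivector. By the Pl\"ucker relation $\sigma_{12}\sigma_{34}+\sigma_{13}\sigma_{42}+\sigma_{14}\sigma_{23}=0$, its sectional curvature differs from $\sum_{i<j}K_{ij}\sigma_{ij}^2$ by at most
\[
3|\delta|\,|\sigma_{13}\sigma_{42}+\sigma_{14}\sigma_{23}|
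\le\tfrac38\big(\sigma_{13}^2+\sigma_{14}^2+\sigma_{23}^2+\sigma_{24}^2\big).
\]
Since $s\le1/2$, the numbers $K_{12}$, $K_{34}$, $K_{13}\pm\frac38$ and $K_{14}\pm\frac38$ all lie in $[-2,-s]$. Hence so does every sectional curvature for $r>0$, and by continuity also for $r=0$.
\end{proof}

\begin{prop}\label{almostflat}
Let $B$ be a closed hyperbolic manifold and $\Phi$ a closed real $2$-form on $B$. There is $\Lambda=\Lambda(B,\Phi)$ with the following property. Let $W$ be a Hermitian bundle over $B$, of any rank, with a unitary connection of curvature $-\sqrt{-1}\,\delta\Phi\cdot\mathrm{Id}$, where $0\le\delta\le1/\Lambda$. Then, for every $l\ge0$, the total space of $W\oplus\R^l$ has a complete metric with curvatures in $[-1-\Lambda\delta,-1+\Lambda\delta]$.
\end{prop}

\begin{proof}
Give each fibre the hyperbolic metric $g_H$ for which the norm $r$ is the distance to the origin. Declare the horizontal spaces of the connection orthogonal to the fibres, and give them the metric $h^2g_B$, where $h=\cosh r$. This defines a complete metric $g$.

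Cover $B$ by finitely many closed balls, and fix a primitive of $\Phi$ on each. Over such a ball, $W$ has a unitary trivialization in which the connection is $d-\sqrt{-1}\,\alpha\cdot\mathrm{Id}$, where $\alpha$ is $\delta$ times the chosen primitive. In this trivialization,
\[
g=g_0-\alpha\otimes V^\flat-V^\flat\otimes\alpha+|V|^2\alpha\otimes\alpha,
\qquad g_0=h^2g_B+g_H.
\]
Here $g_0$ is hyperbolic, and $V$ is the Killing field of $g_0$ generated by the unit scalars acting on $W$.

Use the connection of $g_0$, and measure tensors by their supremum on unit vectors. In the hyperboloid model, $V$ is given by a skew matrix of norm one in the fibre coordinates. It follows that $|V|\le h$ and $|\nabla V|\le2h$. The Killing identity expresses $\nabla^2V$ through the curvature and $V$, so $|\nabla^2V|=O(h)$.

A tensor $\tau$ pulled back from $B$ has covariant derivative equal to the pullback of $\nabla^B\tau$ plus a bounded number of permutations of $\pm\,d\log h\otimes\tau$. Both $d\log h$ and $\nabla d\log h$ are universally bounded. Hence $|\nabla^j\alpha|=O(\delta/h)$ for $j\le2$. Altogether,
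\[
|\nabla^j(g-g_0)|=O(\delta),\qquad j\le2,
\]
with constants depending only on $B$ and $\Phi$.

For small $\delta$, the difference $D$ of the two Levi-Civita connections therefore satisfies $|D|+|\nabla D|=O(\delta)$. The two curvature tensors differ by
\[
(\nabla_XD)(Y,Z)-(\nabla_YD)(X,Z)+D(X,D(Y,Z))-D(Y,D(X,Z)).
\]
This expression involves no traces, so it is $O(\delta)$ with a constant independent of $l$ and of the rank of $W$.
\end{proof}

\end{document}
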